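\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem*{proA}{Proposition A}
\newtheorem*{proB}{Proposition B}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Nondegeneracy and sharp quantitative stability for a class of degenerate elliptic operators with critical growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Baouendi--Grushin operator
$\Delta_\alpha=\Delta_x+(\alpha+1)^2|x|^{2\alpha}\Delta_y$ on $\R^m\times\R^n$, for all $m,n\ge1$ and $\alpha>0$, with homogeneous dimension $Q=m+n(\alpha+1)$. We prove that the extremals of its Sobolev inequality are nondegenerate, and that the Sobolev deficit controls the squared distance to them. We also prove a sharp quantitative form of Struwe's decomposition. A non-negative function of bounded energy that solves $-\Delta_\alpha u=u^{(Q+2)/(Q-2)}$ up to a small error $\Gamma$ lies within
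\[
C\Gamma\quad(Q<6),\qquad C\Gamma|\log\Gamma|^{1/2}\quad(Q=6),\qquad C\Gamma^{\frac{Q+2}{2(Q-2)}}\quad(Q>6)
\]
of a sum of bubbles. No symmetry is assumed, and no formula for the bubble is used.
\end{abstract}
\maketitle

\noindent{\bf Keywords:} Degenerate elliptic operators, critical nonlinearity, nondegeneracy, quantitative stability, homogeneous dimension.

\section{Introduction}

Let $z=(x,y)\in\R^N=\R^m\times\R^n$ with $m,n\ge1$, let $\alpha>0$, and put
\[
a(x)=(\alpha+1)^2|x|^{2\alpha},\qquad \Delta_\alpha=\Delta_x+a(x)\Delta_y,\qquad Q=m+n(\alpha+1).
\]
Write $2^*=\frac{2Q}{Q-2}$ and $p=2^*-1$. Let $\D$ be the completion of $C_0^\infty(\R^N)$ in the Hilbert norm
\[
\|u\|^2=\int\big(|\nabla_xu|^2+a(x)|\nabla_yu|^2\big)\,dz=\int|\nabla_\alpha u|^2\,dz .
\]
The subject of this paper is the Sobolev inequality, with best constant $S>0$,
\begin{equation}\label{sob}
S\|u\|_{2^*}^2\le\|u\|^2,\qquad u\in\D,
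\end{equation}
together with the critical equation
\begin{equation}\label{crit}
-\Delta_\alpha u=|u|^{p-1}u\quad\text{in }\R^N .
\end{equation}
We call a positive solution of \eqref{crit} in $\D$ a \emph{bubble}. Both \eqref{sob} and \eqref{crit} are invariant under
\begin{equation}\label{group}
u\mapsto u_P(x,y)=\ep^{-\frac{Q-2}2}u\Big(\frac x\ep,\frac{y-\eta}{\ep^{\alpha+1}}\Big),
\qquad P=(\ep^{\alpha+1},\eta)\in\HH:=(0,\infty)\times\R^n,
\end{equation}
but not under translations in $x$. We give $\HH$ its hyperbolic metric.

Chen, Liao and Zhang \cite{CLZ} studied the Dirichlet problem for \eqref{crit} with a logarithmic perturbation. They assume that $S$ is attained and use an extremal as a test function below the first level of noncompactness. To go beyond that level, by blow-up analysis or finite-dimensional reduction, one needs more. One must know the kernel of the linearized operator, and how close an approximate solution is to a sum of bubbles.

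To state what is known, let $\|\cdot\|_*$ be the norm of the dual of $\D$, and set
\[
\Gamma(u)=\big\|\Delta_\alpha u+|u|^{p-1}u\big\|_*,\qquad
\zeta(t)=\begin{cases}t,&2<Q<6,\\ t(1+|\log t|)^{1/2},&Q=6,\\ t^{p/2},&Q>6.\end{cases}
\]
For the Laplacian, the results of Bianchi--Egnell \cite{BE}, Struwe \cite{St}, Ciraolo--Figalli--Maggi \cite{CFM}, Figalli--Glaudo \cite{FG} and Deng--Sun--Wei \cite{DSW} give a complete answer.

\begin{proA}
Let $\alpha=0$ and $Q=N\ge3$. The Sobolev deficit controls the squared distance to the extremals. A non-negative function whose energy is close to that of $\nu$ Talenti bubbles lies within $C\zeta(\Gamma(u))$ of a sum of $\nu$ of them. This rate is optimal for $\nu\ge2$.
\end{proA}

These proofs rest on the explicit bubble and the explicit spectrum of its linearization. For general $\alpha>0$ neither is available. Monti and Morbidelli \cite{MM} found the conformal symmetry of \eqref{crit}, and Monti conjectured that the extremals are radial in $x$. The following results of Monti \cite{M}, Beckner \cite{Be} and Dou--Sun--Wang--Zhu \cite{DSWZ} are recalled in \cite{CLZ}.

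\begin{proB}
The constant $S$ is attained by a function radial in $x$ if $m=1$, if $(m,n,\alpha)=(2,1,1)$, or if $2^*$ is an integer. If $(m,n)\ne(2,1)$, the extremal among functions radial in $x$ is unique up to \eqref{group} and constant multiples.
\end{proB}

For functions radial in $x$, equation \eqref{crit} becomes an equation on hyperbolic space. In that setting, and in certain ranges of the parameters, uniqueness was proved in \cite{MS}, nondegeneracy in \cite{CPY,GS}, and stability in \cite{BGKM}. The linearized Grushin operator is also studied in \cite{WZ}. Global compactness for $\alpha=1$ is treated in \cite{DY}, and stability of the Sobolev inequality on groups of Heisenberg type in \cite{Y}. We know of no earlier stability theorem for \eqref{sob} or \eqref{crit} that covers all functions and all parameters.

As a first step we show in Proposition \ref{class} that there is a bubble $U$, radial in $x$ and in $y$, such that every bubble is one of the $U_P$. The extremals of \eqref{sob} are the nonzero multiples of these functions. With this notation, the main results hold for all $m,n\ge1$ and $\alpha>0$.

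\begin{Thm}\label{T1}
The solutions $\phi\in\D$ of
\begin{equation}\label{lin}
-\Delta_\alpha\phi=pU^{p-1}\phi
\end{equation}
form the $(n+1)$-dimensional space spanned by $\partial_{y_1}U,\dots,\partial_{y_n}U$ and
\[
\tfrac{Q-2}2U+x\cdot\nabla_xU+(\alpha+1)y\cdot\nabla_yU .
\]
\end{Thm}

\begin{Thm}\label{T2}
There is $c=c(m,n,\alpha)>0$ such that
\[
\|u\|^2-S\|u\|_{2^*}^2\ge c\inf_{b\in\R,\ P\in\HH}\|u-bU_P\|^2\qquad\text{for all }u\in\D .
\]
\end{Thm}

For an integer $\nu\ge1$ write $\dist_\nu(u)=\inf\|u-\sum_{i=1}^\nu U_{P_i}\|$, the infimum being over $P_1,\dots,P_\nu\in\HH$.

\begin{Thm}\label{T3}
For each $\nu\ge1$ there is $C=C(m,n,\alpha,\nu)$ such that every $0\le u\in\D$ with $\big|\|u\|^2-\nu S^{Q/2}\big|\le\frac12S^{Q/2}$ satisfies
\[
\dist_\nu(u)\le C\zeta(\Gamma(u)).
\]
If $\nu=1$, then $\zeta(t)$ may be replaced by $t$ for every $Q$. If $\nu\ge2$ and $Q\ge6$, there is a sequence of such functions with $0<\Gamma(u_k)\to0$ and $\dist_\nu(u_k)\ge c\,\zeta(\Gamma(u_k))$.
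\end{Thm}

The main difficulty is in the $x$ directions, where the translation modes of the case $\alpha=0$ must be shown to leave the kernel. Differentiating \eqref{crit} in $x_1$ produces the term $\partial_1a\,\Delta_yU$, which has no sign. It does have a sign when tested against a function that decreases in $|y|$, and the relevant first eigenfunctions do decrease in $|y|$. This is close in spirit to the comparison by Steiner symmetrization in \cite{ADLT}.

For the radial mode we use the energy function of Kwong--Li \cite{KL} and Mancini--Sandeep \cite{MS}, with the comparison argument of Shioji--Watanabe \cite{SW}. Theorem \ref{T2} follows the scheme of \cite{BE}. Theorem \ref{T3} follows that of \cite{FG,DSW}, with Hardy's inequality and hyperbolic convexity in place of pointwise estimates on bubble trees. Our constants come from compactness and are not explicit. We do not treat $L^r$ norms of the gradient with $r\ne2$.

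\section{Preliminaries}

\noindent{\bf Notations.} Integrals without a domain are over $\R^N$, and $\langle\cdot,\cdot\rangle$ is the inner product of $\D$. We write $A\asymp B$ if $cB\le A\le CB$. We put
\[
\rho=\big(|x|^{2(\alpha+1)}+|y|^2\big)^{\frac1{2(\alpha+1)}},\qquad \gamma=\frac{Q-2}2,\qquad s=\frac{\gamma}{\alpha+1}.
\]
Then $|\{\rho<r\}|=cr^Q$ and $|\nabla_\alpha\rho|\le1$. The operator $\mathcal G=(-\Delta_\alpha)^{-1}$ is the Riesz isometry from the dual of $\D$ onto $\D$. A function is \emph{$y$-decreasing} if it is a nonincreasing function of $|y|$ for each fixed $x$.

\subsection{Local regularity and conformal invariance}
We use three standard facts.

\smallskip
(F1) $\D=\{u\in L^{2^*}:\nabla_\alpha u\in L^2\}$, and $\D$ is stable under truncation. A bounded sequence in $\D$ has an almost everywhere convergent subsequence, by Rellich's theorem in $\{x\ne0\}$. Hence $\D$ embeds compactly in $L^2(V\,dz)$ whenever $0\le V\in L^{Q/2}$.

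(F2) Weak solutions of $-\Delta_\alpha u=Vu$ with $V\in L^\infty_{\rm loc}$ are locally bounded and continuous. A non-negative weak supersolution of $-\Delta_\alpha$ on a connected open set is either zero or locally bounded away from zero \cite{FL,GL}. Solutions of \eqref{crit} in $\D$ are locally bounded; see \cite{L} and \cite[Section 5]{CLZ}.

(F3) For $x\ne0$, use the coordinates $(|x|^{\alpha+1},y)\in\HH$ and $\omega=x/|x|\in\mathbb S^{m-1}$, and set $\hat u=|x|^\gamma u$. A direct computation gives
\begin{equation}\label{hyp}
|x|^{\gamma+2}\Delta_\alpha u=(\alpha+1)^2\big(\Delta_{\HH}+s(n-s)\big)\hat u+\Delta_\omega\hat u,\qquad
|u|^{2^*}dz=\frac{|\hat u|^{2^*}}{\alpha+1}\,dV_{\HH}\,d\omega .
\end{equation}
The isometries $T$ of $\HH$ act by $\hat u\mapsto\hat u\circ T^{-1}$. This action preserves $\|\cdot\|$, $\|\cdot\|_{2^*}$ and \eqref{crit}. It is generated by \eqref{group}, by $O(n)$, and by the Kelvin transform $\rho^{2-Q}u(x/\rho^2,y/\rho^{2(\alpha+1)})$; see \cite{MM,M}.

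\smallskip
Let $o=(1,0)\in\HH$, and let $t$ denote the hyperbolic distance to $o$. Then
\begin{equation}\label{cosh}
\cosh t=\frac{1+\rho^{2(\alpha+1)}}{2|x|^{\alpha+1}} .
\end{equation}

\subsection{Compactness modulo symmetries}

\begin{Lem}\label{hardy}
For $u\in\D$,
\[
\sum_{j\in\mathbb Z}4^j|\{|u|>2^j\}|^{2/2^*}\le C\|u\|^2,\qquad \int\frac{u^2}{\rho^2}\le C\|u\|^2 .
\]
\end{Lem}
\begin{proof}
Apply \eqref{sob} to the functions $\min\{(|u|-2^{j-1})_+,2^{j-1}\}$, whose gradients have disjoint supports, and sum over $j$. The second inequality follows from the first, since $\int_E\rho^{-2}\le C|E|^{2/2^*}$ for every measurable set $E$.
\end{proof}

\begin{Lem}\label{cc}
$(a)$ Let $u_k$ be bounded in $\D$, with $\|u_k\|_{2^*}\ge c>0$. After transformations \eqref{group}, a subsequence has a nonzero weak limit.

$(b)$ If $\|u_k\|_{2^*}=1$ and $\|u_k\|^2\to S$, then after such transformations a subsequence converges strongly to an extremal.
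\end{Lem}
\begin{proof}
$(a)$ The numbers $b_j=2^{j2^*}|\{|u_k|>2^j\}|$ satisfy $\sum b_j\ge c$ and $\sum b_j^{2/2^*}\le C$. So $\sup_jb_j\ge c$. After a dilation, $E_k=\{|u_k|>1\}$ therefore has measure at least some $c_0>0$.

Let $w=\min\{(2|u_k|-1)_+,1\}$. Both $\|w\|$ and $|\{w>0\}|$ are bounded. For $R\ge1$, let $\chi(x)$ vanish for $|x|\le R$ and equal $1$ for $|x|\ge2R$, with $|\nabla\chi|\le2$. The Gagliardo--Nirenberg inequality gives
\[
\|\chi w\|_{\frac N{N-1}}\le C\|\nabla_x(\chi w)\|_1^{m/N}\|\chi\nabla_yw\|_1^{n/N}\le CR^{-\alpha n/N}.
\]
Fix $R$ so that $|E_k\cap\{|x|<2R\}|\ge c_0/2$. For $l\in\mathbb Z^n$ let $K_l=\{|x|<2R\}\times(l+[0,1)^n)$. Apply \eqref{sob} to $w$ times the translates of a fixed cutoff equal to $1$ on $K_0$. This yields $\sum_l|E_k\cap K_l|^{2/2^*}\le C$. Hence $|E_k\cap K_l|\ge c$ for some $l$. Translate $K_l$ to $K_0$ and use almost everywhere convergence.

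$(b)$ Let $u\ne0$ be the weak limit from $(a)$, and put $\theta=\|u\|_{2^*}^{2^*}$. The Brezis--Lieb lemma gives
\[
S=\|u\|^2+\lim\|u_k-u\|^2\ge S\big(\theta^{2/2^*}+(1-\theta)^{2/2^*}\big).
\]
So $\theta=1$ and $u_k\to u$ in $\D$.
\end{proof}

If $u$ is an extremal, so is $|u|$. By (F2), every extremal is therefore a multiple of a bubble.

\subsection{Basic estimates for bubbles and first eigenfunctions}

\begin{Lem}\label{point}
Let $U$ be any bubble. Let $\phi=U$, or let $\phi\in\D$ solve \eqref{lin}. Then
\[
U\asymp(1+\rho)^{2-Q},\qquad \hat U\asymp e^{-st},\qquad |\hat\phi|+|\nabla\hat\phi|\le Ce^{-st}.
\]
If $\hat\phi$ depends only on $(t,\omega)$, then also
\begin{equation}\label{dy}
|\nabla_y\phi|\le C(1+\rho)^{1-Q-\alpha}.
\end{equation}
\end{Lem}
\begin{proof}
Apply (F2) in $\{\rho\le1\}$ to $U$, to $\phi$, and to their Kelvin transforms. This gives $U\asymp(1+\rho)^{2-Q}$ and $|\phi|\le CU$. By \eqref{cosh}, $\hat U\asymp e^{-st}$.

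By \eqref{hyp}, $\hat\phi$ solves a uniformly elliptic equation with bounded coefficients on $\HH\times\mathbb S^{m-1}$. Interior estimates bound $\nabla\hat\phi$. Finally, with $h=|x|^{\alpha+1}$,
\[
|\nabla_yt|=\frac{|y|}{h\sinh t}\le\frac2{\sqrt{(1+h)^2+|y|^2}}\le C(1+\rho)^{-\alpha-1}.
\]
This proves \eqref{dy}.
\end{proof}

Let $\Pi$ be a half-space $\{x_1>\tau\}$ or $\{y_1>\tau\}$. Let $\D(\Pi)$ consist of the functions in $\D$ that vanish outside $\Pi$. For $0<V\in L^{Q/2}\cap L^\infty$, put
\[
\mu(V,\Pi)=\inf\Big\{\|\phi\|^2:\ \phi\in\D(\Pi),\ \int V\phi^2=1\Big\}.
\]

\begin{Lem}\label{eig}
The number $\mu(V,\Pi)$ is a simple eigenvalue of $-\Delta_\alpha\phi=\mu V\phi$ in $\D(\Pi)$. It has a positive eigenfunction, and no other eigenvalue has a non-negative eigenfunction. If $\Pi=\{x_1>\tau\}$ and $V$ is $y$-decreasing, then the positive eigenfunction is $y$-decreasing.
\end{Lem}
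\begin{proof}
The infimum is attained, by (F1). The absolute value of a minimizer is a minimizer, so by (F2) every minimizer has a strict sign. Simplicity and the second assertion follow by orthogonality.

Let $\phi>0$ be a minimizer, and let $\phi^*$ be its symmetric decreasing rearrangement in $y$, for each fixed $x$. We use three properties of rearrangement from \cite{LL}. Nonexpansivity in $L^2$ gives $\int|\nabla_x\phi^*|^2\le\int|\nabla_x\phi|^2$. The P\'olya--Szeg\H{o} inequality in each fibre gives $\int a|\nabla_y\phi^*|^2\le\int a|\nabla_y\phi|^2$. The Hardy--Littlewood inequality gives $\int V\phi^{*2}\ge\int V\phi^2$. So $\phi^*$ is a minimizer too, and $\phi^*=\phi$ by simplicity.
\end{proof}

\section{Nondegeneracy of bubbles}

\subsection{Symmetry of bubbles}

\begin{Lem}\label{hrad}
Let $U$ be a bubble. After a transformation \eqref{group}, $\hat U$ depends only on $(t,\omega)$ and is nonincreasing in $t$. In particular $U$ is $y$-decreasing. Moreover $\partial_{|y|}U<0$ wherever $x\ne0$ and $y\ne0$.
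\end{Lem}
\begin{proof}
We first move planes in $y_1$. On $\Pi=\{y_1>\tau\}$, let $w_\tau$ be the reflection of $U$ across $\partial\Pi$, minus $U$. Let $A_\tau=\Pi\cap\{w_\tau<0\}$. Testing the equation for $w_\tau$ with $w=w_\tau1_{A_\tau}$ gives
\[
\|w\|^2\le p\int U^{p-1}w^2\le C\Big(\int_{A_\tau}U^{2^*}\Big)^{2/Q}\|w\|^2 .
\]
So $w_\tau\ge0$ whenever $\int_{A_\tau}U^{2^*}$ is small, and in particular for large $\tau$.

Let $\tau_0$ be the least number such that $w_\tau\ge0$ for all $\tau\ge\tau_0$. It is finite, since $U$ is positive and decays. If $w_{\tau_0}\not\equiv0$, then $w_{\tau_0}>0$ by (F2). Dominated convergence then gives $\int_{A_\tau}U^{2^*}\to0$ as $\tau\to\tau_0$, which contradicts the choice of $\tau_0$. Thus $U$ is even about $y_1=\tau_0$ and nonincreasing beyond it. Consequently each $w_\tau$ has one sign.

Every reflection $T$ of $\HH$ is conjugate to $y_1\mapsto-y_1$. By (F3), $\hat U-\hat U\circ T$ therefore has one sign on $H\times\mathbb S^{m-1}$, where $H$ is either side of the fixed hyperplane of $T$.

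Let $d\mathfrak m=\big(\int\hat U^{2^*}d\omega\big)dV_{\HH}$. The density is $O(e^{-Qt/(\alpha+1)})$, and $Q/(\alpha+1)>n$. So $F(P)=\int\dist(P,P')^2\,d\mathfrak m(P')$ is finite and attains its minimum. We may assume that it does so at $o$.

Suppose that $o$ lies in the open side $H$. If $\hat U\le\hat U\circ T$ on $H$ and the two functions differ, then $F(To)<F(o)$, which is impossible. Hence $\hat U\ge\hat U\circ T$ on $H$. By continuity this remains true when $o\in\partial H$. Taking for $T$ the reflection exchanging $P$ and $P'$, we find that $\hat U(P,\omega)\ge\hat U(P',\omega)$ whenever $\dist(o,P)\le\dist(o,P')$.

Finally, $-\partial_{y_1}U\ge0$ solves \eqref{lin} on each component of $\{x\ne0,\ y_1>0\}$. It does not vanish identically there, because $U$ decays. So it is positive.
\end{proof}

From now on bubbles are centred as in Lemma \ref{hrad}.

\begin{Lem}\label{trans}
Let $U$ be a bubble. Let $\phi=U$, or let $\phi\in\D$ solve \eqref{lin} with $\hat\phi$ depending only on $(t,\omega)$. Then
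\[
\int\partial_{x_1}a\;\nabla_yU\cdot\nabla_y\phi=0 .
\]
\end{Lem}
\begin{proof}
For $|\tau|\le1$ write $g^\tau(x,y)=g(x+\tau e_1,y)$. By \eqref{dy} and (F1), $U^\tau$ and $\phi^{-\tau}$ belong to $\D$. Test the equation of $U$ with $\phi^{-\tau}$, test the equation of $\phi$ with $U^\tau$, and subtract. We obtain
\begin{equation}\label{diff}
\int(a^\tau-a)\nabla_yU^\tau\cdot\nabla_y\phi=\int\big((U^\tau)^p\phi+U^\tau\Delta_\alpha\phi\big).
\end{equation}

If $\phi=U$, subtract $\frac{p-1}{p+1}\big((U^\tau)^{p+1}-U^{p+1}\big)$ from the integrand on the right. If $\phi$ solves \eqref{lin}, add $(p-1)U^p\phi$ to it. Both corrections have integral zero. Since $U^\tau\asymp U$ and $|\phi|\le CU$, the corrected integrand is $O(U^{p-1}(U^\tau-U)^2)$ in both cases. The right side of \eqref{diff} is therefore $O(\tau^2\|\nabla_xU\|_2^2)$.

By \eqref{dy}, $|\nabla_yU^\tau||\nabla_y\phi|\le C\mathcal B$, where $\mathcal B=(1+\rho)^{2-2Q-2\alpha}$. Since $2\alpha-1>-1$, we have $\partial_{x_1}a\in L^1(\mathcal B\,dz)$, and $(a^\tau-a)/\tau\to\partial_{x_1}a$ in this space. Divide \eqref{diff} by $\tau$ and let $\tau\to0$.
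\end{proof}

\begin{Lem}\label{xrad}
Every bubble is radial in $x$.
\end{Lem}
\begin{proof}
For $\tau\ge0$ let $\Pi_\tau=\{x_1>\tau\}$. Denote by $\bar U$ and $\bar a$ the reflections of $U$ and $a$ across $\partial\Pi_\tau$. Put
\[
w=(\bar U-U)1_{\Pi_\tau},\qquad V_\tau=p\int_0^1\big(\theta U+(1-\theta)\bar U\big)^{p-1}d\theta,\qquad \mu(\tau)=\mu(V_\tau,\Pi_\tau).
\]
By \eqref{dy}, $w\in\D(\Pi_\tau)$. The potential $V_\tau$ is $y$-decreasing, and $\bar a\le a$ on $\Pi_\tau$. For $\phi\in\D(\Pi_\tau)$, the equations of $U$ and $\bar U$ give
\begin{equation}\label{mp}
\langle w,\phi\rangle-\int V_\tau w\phi=\int(a-\bar a)\nabla_y\bar U\cdot\nabla_y\phi .
\end{equation}

Suppose that $\tau>0$ and $\mu(\tau)=1$, and take for $\phi$ the positive first eigenfunction. The left side of \eqref{mp} vanishes. The right side is positive, by Lemmas \ref{eig} and \ref{hrad} and because $a>\bar a$ on $\Pi_\tau$. Hence $\mu(\tau)\ne1$ for all $\tau>0$.

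The function $\mu$ is continuous on $[0,\infty)$. Indeed, $V_\tau$ varies continuously in $L^{Q/2}$. Upper semicontinuity follows by using test functions compactly supported in $\Pi_\tau$. Lower semicontinuity follows from the compactness in (F1).

Next, $\mu(\tau)\to\infty$ as $\tau\to\infty$. To see this, let $\phi_\tau\in\D(\Pi_\tau)$ have norm $1$. Clearly $\int U^{p-1}\phi_\tau^2\to0$. The reflections $\bar\phi_\tau$ satisfy $\|\bar\phi_\tau\|\le1$ and $\|\nabla_y\bar\phi_\tau\|_2\le C\tau^{-\alpha}$. Their weak limits are independent of $y$, hence zero. So $\int\bar U^{p-1}\phi_\tau^2=\int U^{p-1}\bar\phi_\tau^2\to0$ as well.

It follows that $\mu(\tau)>1$ for $\tau>0$, and that $\mu(0)\ge1$. Now take $\tau=0$, so that $\bar a=a$. If $w\ne0$, then \eqref{mp} shows that $w$ is a first eigenfunction. One of $\pm w$ is then positive and $y$-decreasing. Therefore
\[
\int\partial_{x_1}a\,|\nabla_yU|^2=-\int_{\Pi_0}\partial_{x_1}a\;\nabla_yw\cdot\nabla_y(U+\bar U)\ne0,
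\]
contrary to Lemma \ref{trans}. So $U$ is even in $x_1$. The direction of the $x_1$ axis was arbitrary.
\end{proof}

\subsection{The radial mode}
By Lemmas \ref{hrad} and \ref{xrad}, a bubble has the form $\hat U=(\alpha+1)^{2/(p-1)}v(t)$, where
\[
v''+n\coth t\,v'+s(n-s)v+v^p=0,\qquad v'(0)=0,\qquad v\asymp e^{-st},\qquad |v'|\le Cv .
\]
Write $\mathsf s=\sinh t$, and set
\[
\beta=\frac n{Q-1},\qquad \sigma=\frac{n-\beta}2,\qquad W=\mathsf s^\sigma v .
\]
Note that $\sigma(p-1)=2\beta$. Also $\beta\le\frac1{\alpha+1}$ and $\sigma\le s$, with equality in either exactly when $m=1$. The equation becomes
\begin{equation}\label{Weq}
W''+\beta\coth t\,W'+\mathsf s^{-2\beta}(KW+W^p)=0,\qquad K=A\mathsf s^{2\beta}-B\mathsf s^{2\beta-2},
\end{equation}
where
\[
A=\frac14\Big(\beta^2-\frac{(m-2)^2}{(\alpha+1)^2}\Big),\qquad B=\sigma(n-1-\sigma).
\]
Define
\[
E=E[W]=\frac12\mathsf s^{2\beta}W'^2+\frac12KW^2+\frac{W^{p+1}}{p+1}.
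\]
By \eqref{Weq},
\[
E'=\tfrac12K'W^2,\qquad K'=2\mathsf s^{2\beta-3}\cosh t\,\big(\beta A\mathsf s^2+(1-\beta)B\big).
\]

\begin{Lem}\label{Epos}
We have $E>0$ on $(0,\infty)$. Moreover $W$ is bounded, and $W'\to0$ as $t\to\infty$.
\end{Lem}
\begin{proof}
We have $A\ge0$ for $m\le2$ and $A<0$ for $m\ge3$. We have $B<0$ for $n=1$ and $B>0$ for $n\ge2$. If $n\ge2$, then $E=O(t^{n+\beta-2})\to0$ as $t\to0$. If $m\ge3$, then $E=O\big(e^{(\beta-\frac{m-2}{\alpha+1})t}\big)\to0$ as $t\to\infty$. There are four cases.
\begin{itemize}
\item If $n=1$ and $m\le2$, then $K>0$.
\item If $n=1$ and $m\ge3$, then $E$ strictly decreases to $0$.
\item If $n\ge2$ and $m\le2$, then $E$ strictly increases from $0$.
\item If $n\ge2$ and $m\ge3$, then $E$ increases from $0$ and afterwards decreases to $0$.
\end{itemize}
In each case $E>0$.

For large $t$ we have $W\asymp e^{(\sigma-s)t}$ and $|W'|\le CW$. This proves the last assertion for $m\ge2$. For $m=1$ we have $A=0$, so \eqref{Weq} gives $(\mathsf s^\beta W')'=O(e^{-\beta t})$. Again $W'\to0$.
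\end{proof}

\begin{Lem}\label{ode}
$(a)$ There is only one centred bubble $U$.

$(b)$ If $\phi\in\D$ solves \eqref{lin} and $\hat\phi$ depends only on $t$, then $\phi=0$.
\end{Lem}
\begin{proof}
In case $(a)$, let $\tilde U$ be another centred bubble, and put $g=\tilde U/U$ and $h(g)=g^p-g$. In case $(b)$, put $g=\phi/U$ and $h(g)=(p-1)g$. In both cases $g$ is a bounded smooth function of $t$ with $g'(0)=0$, and
\begin{equation}\label{geq}
(\mathsf s^nv^2g')'=-\mathsf s^nv^{p+1}h(g),\qquad \int_0^\infty\mathsf s^nv^{p+1}h(g)\,dt=0 .
\end{equation}
The second identity follows by testing each of the two equations with the other solution. Integrating \eqref{geq} from $t$ to $\infty$ gives $|g'|\le Cv^{p-1}$ for $t\ge1$. Equivalently,
\begin{equation}\label{gp}
\mathsf s^{2\beta}|g'|\le CW^{p-1}\qquad(t\ge1).
\end{equation}

If $h(g(0))=0$, uniqueness for the initial value problem shows that $g$ is constant, and we are done. Otherwise we may assume $h(g(0))>0$, by exchanging $U$ and $\tilde U$ or by changing the sign of $\phi$. Let $(0,T)$, with $T\le\infty$, be the maximal interval on which $g'<0$. By \eqref{geq}, $\int_0^T\mathsf s^nv^{p+1}h(g)\,dt=0$. Hence $h(g(T))<0$, where $g(\infty)$ denotes the limit.

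In case $(a)$ put
\[
X=E[gW]-g^2E=\mathsf s^{2\beta}\Big(gg'WW'+\frac12g'^2W^2\Big)+\frac{g^{p+1}-g^2}{p+1}W^{p+1}.
\]
Then $X'=-2gg'E$. In case $(b)$ put
\[
X=\frac d{d\theta}\Big|_{\theta=0}E[W+\theta gW]-2gE=\mathsf s^{2\beta}g'WW'+\frac{p-1}{p+1}gW^{p+1}.
\]
Then $X'=-2g'E$.

In both cases $X(0+)=0$. By Lemma \ref{Epos}, $X$ is strictly increasing on $(0,T)$. As $t\to T$, however, the terms containing $g'$ tend to zero; for $T=\infty$ this uses \eqref{gp} and Lemma \ref{Epos}. The remaining term is negative near $T$. So $\limsup_{t\to T}X\le0$, a contradiction.
\end{proof}

Together with Lemma \ref{cc}, this proves the following.

\begin{Prop}\label{class}
There is a bubble $U$ with $\hat U$ a nonincreasing function of $t$, and the bubbles are exactly the functions $U_P$, $P\in\HH$. Their nonzero multiples are the extremals of \eqref{sob}. In particular $\|U\|^2=\int U^{2^*}=S^{Q/2}$.
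\end{Prop}

\subsection{Proof of Theorem \ref{T1}}
The function $\hat U_P$ is a fixed function of the distance to $P$. By interior estimates, all derivatives of $\hat U$ are $O(\hat U)$. Hence $P\mapsto U_P^p$ is $C^2$ into $L^{(2^*)'}$, and $P\mapsto U_P=\mathcal GU_P^p$ is $C^2$ into $\D$. Let $Z_{P,e}$ be the derivative of the latter map in the direction $e\in T_P\HH$. It solves the equation linearized at $U_P$, and $|Z_{P,e}|\le C|e|U_P$. The functions $Z_{o,e}$ form the space described in the theorem.

Let $\phi\in\D$ solve \eqref{lin} and be orthogonal to all $Z_{o,e}$. We must show that $\phi=0$.

\smallskip
\noindent{\bf Step 1: $\phi$ is radial in $x$.}
Let $\psi$ be the part of $\phi$ that is odd in $x_1$. It solves \eqref{lin}. Since $U$ is an extremal, the second variation gives $\|\xi\|^2\ge p\int U^{p-1}\xi^2$ for all $\xi\perp U$. This applies to all odd $\xi$, so $\mu(pU^{p-1},\{x_1>0\})\ge1$.

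If $\psi\ne0$, its restriction to $\{x_1>0\}$ is therefore a first eigenfunction. By Lemma \ref{eig} we may take it positive and $y$-decreasing. By simplicity it is invariant under the isometries of $\HH$ fixing $o$, so Lemma \ref{trans} applies to $\psi$. But
\[
\int\partial_{x_1}a\;\nabla_yU\cdot\nabla_y\psi=2\int_{\{x_1>0\}}\partial_{x_1}a\;\nabla_yU\cdot\nabla_y\psi>0 .
\]
Hence $\psi=0$. The direction of the $x_1$ axis was arbitrary.

\smallskip
\noindent{\bf Step 2: $\hat\phi$ depends only on $t$.}
The function $-\partial_{y_1}U$ is a positive solution of \eqref{lin} in $\D(\{y_1>0\})$. By Lemma \ref{eig}, the part of $\phi$ that is odd in $y_1$ is a multiple of it. That part is also orthogonal to $\partial_{y_1}U$, so it vanishes. The isometries fixing $o$ preserve $U$ and the space $\{Z_{o,e}\}$. Conjugating by them, we see that $\hat\phi$ is invariant under every reflection of $\HH$ fixing $o$.

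\smallskip
Lemma \ref{ode}$(b)$ now gives $\phi=0$.\qed

\section{One bubble: Proof of Theorem \ref{T2}}

By (F1), the problem $-\Delta_\alpha\phi=\mu U^{p-1}\phi$ has discrete spectrum. Its first eigenvalue is $1$, with eigenfunction $U$. By the second variation and Theorem \ref{T1}, the next eigenvalue is $p$, with eigenspace $\{Z_{o,e}\}$. Let $\mu_*>p$ be the following one.

Let $\|u\|=1$, and suppose that the distance from $u$ to $\{bU_P\}$ is small. Since $U_P\rightharpoonup0$ as $P\to\infty$ in $\HH$, this distance is attained. By invariance we may write $u=bU+\phi$, where $\|\phi\|$ is the distance and $\phi$ is orthogonal to $U$ and to all $Z_{o,e}$. Taylor's formula, with $S\|U\|_{2^*}^{2-2^*}=1$, gives
\[
\|u\|^2-S\|u\|_{2^*}^2=\|\phi\|^2-p\int U^{p-1}\phi^2+o(\|\phi\|^2)\ge\Big(1-\frac p{\mu_*}+o(1)\Big)\|\phi\|^2 .
\]

If the theorem failed, there would be $u_k$ of norm $1$ for which the deficit divided by the squared distance tends to $0$. The distances are at most $1$, so the deficits tend to $0$. By Lemma \ref{cc}$(b)$ and Proposition \ref{class}, the distances tend to $0$ along a subsequence. This contradicts the preceding estimate.\qed

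\section{Several bubbles: Quantitative decomposition}

For $P_1,\dots,P_\nu\in\HH$ write
\[
U_i=U_{P_i},\qquad Z_{i,e}=Z_{P_i,e},\qquad d_{ij}=\dist(P_i,P_j),\qquad q_{ij}=e^{-sd_{ij}},\qquad q=\max_{i\ne j}q_{ij},
\]
with $q=0$ if $\nu=1$. Put
\[
\Theta=\sum_iU_i,\qquad f=\Theta^p-\sum_iU_i^p=\sum_iU_i\big(\Theta^{p-1}-U_i^{p-1}\big).
\]
Let $\mathcal T$ be the span of all the $Z_{i,e}$, and let $\mathsf P$ be the orthogonal projection onto $\mathcal T^\perp$. Throughout this section $q$ is small, and constants may depend on $\nu$.

\subsection{Estimates of interaction terms}
By (F3), $\int U_i^pU_j=I(d_{ij})$ for a function $I$ of one variable.

\begin{Lem}\label{inter}
The following estimates hold.

$(a)$ $-I'(d)\asymp e^{-sd}$ for large $d$, and $I(d_{ij})\le Cq_{ij}$.

$(b)$ $\|f\|_*\le C\zeta(q)$. If $\nu\ge2$ and $Q\ge6$, then also $\|f\|_*\ge c\zeta(q)$.

$(c)$ There is $b>1$ such that, for $|e|\le1$,
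\[
\int fZ_{i,e}=\sum_{j\ne i}I'(d_{ij})\,\partial_{P_i}d_{ij}[e]+O(q^b).
\]
\end{Lem}
\begin{proof}
An isometry of $\HH$ moves $(P_i,P_j)$ to $(o,(e^{d_{ij}},0))$. It preserves integrals of expressions homogeneous of degree $p+1$ in the bubbles, and dual norms of expressions of degree $p$. For a single pair we may therefore assume
\begin{equation}\label{tower}
U_i=U,\qquad U_j=q_{ij}\,U\Big(\frac xL,\frac y{L^{\alpha+1}}\Big)\asymp q_{ij}\Big(1+\frac\rho L\Big)^{2-Q},\qquad L=q_{ij}^{-1/\gamma}.
\end{equation}

$(a)$ The bound on $I$ follows from $U^p\in L^1$. Let $Z$ be the derivative of $U_i$ as $P_i$ moves away from $P_j$ at unit speed. Then $I'(d_{ij})=p\int U^{p-1}ZU_j$, and $U_j/q_{ij}\to U(0)$ boundedly. The integral of $U^p_{(\ep^{\alpha+1},0)}$ equals $\ep^\gamma\int U^p$, so $p\int U^{p-1}Z=-s\int U^p$. Thus $I'(d)e^{sd}\to-sU(0)\int U^p$.

$(b)$ Let $\Omega_i$ be the set where $U_i$ is the largest of the bubbles. On it,
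\begin{equation}\label{fpt}
0\le f\le CU_i^{p-1}\sum_{j\ne i}U_j .
\end{equation}
In the normalization \eqref{tower}, put $R=L^{1/2}=q_{ij}^{-1/(Q-2)}$. The set $\{U_j\le U_i\}$ lies in $\{\rho\le CR\}$. By Lemma \ref{hardy},
\[
\big\|U_i^{p-1}U_j1_{\{U_j\le U_i\}}\big\|_*^2\le Cq_{ij}^2\int_{\{\rho\le CR\}}(1+\rho)^{-6}\asymp\zeta(q_{ij})^2 .
\]
If $|g_1|\le g_2$, then $\|g_1\|_*\le\|g_2\|_*$. So the upper bound follows.

For the lower bound take a pair with $q_{ij}=q$. On $\{\rho\le R\}$ we have $U_j\asymp q\le CU_i$. Hence
\[
f\ge U_i\big((U_i+U_j)^{p-1}-U_i^{p-1}\big)\ge cq(1+\rho)^{-4}
\]
there. Let $\xi=\big((1+\rho)^{-2}-(1+R)^{-2}\big)_+$ and $J=\int_{\{\rho\le R\}}(1+\rho)^{-6}$. Then $\|\xi\|^2\le CJ$ and $\int f\xi\ge cqJ$. Thus $\|f\|_*\ge cqJ^{1/2}\asymp\zeta(q)$.

$(c)$ Fix $1<b<\min\{2,\frac{p+1}2\}$. In the normalization \eqref{tower},
\[
\int U_i^{p+1-b}U_j^b\le Cq_{ij}^b,
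\]
because $(Q-2)(p+1-b)>Q$. On $\Omega_i$ use Taylor's formula, and on $\Omega_l$ with $l\ne i$ use \eqref{fpt}. In both cases we get
\[
\Big|f-pU_i^{p-1}\sum_{j\ne i}U_j\Big|\,U_i\le C\sum_l\sum_{j\ne l}U_l^{p+1-b}U_j^b .
\]
Finally, $|Z_{i,e}|\le CU_i$ and $p\int U_i^{p-1}Z_{i,e}U_j=I'(d_{ij})\,\partial_{P_i}d_{ij}[e]$.
\end{proof}

For $i\ne j$ and unit vectors $e,e'$, we have $\langle Z_{i,e},Z_{j,e'}\rangle=p\int U_i^{p-1}Z_{i,e}Z_{j,e'}=O(q)$. Also $\|U_P-U_{P'}\|\asymp\min\{1,\dist(P,P')\}$. Integrating along geodesics, we deduce that for each fixed $M$ and small $q$,
\begin{equation}\label{bilip}
\Big\|\sum_i(U_{P_i'}-U_{P_i})\Big\|\asymp\max_i\dist(P_i,P_i')\qquad\text{if }\max_i\dist(P_i,P_i')\le M .
\end{equation}

\begin{Lem}\label{inv}
For small $q$ and all $\phi\in\mathcal T^\perp$,
\[
\|\phi\|\le C\big\|\mathsf P\big(\phi-p\mathcal G(\Theta^{p-1}\phi)\big)\big\| .
\]
\end{Lem}
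\begin{proof}
Otherwise there is a sequence with $q\to0$, $\phi\in\mathcal T^\perp$ and $\|\phi\|=1$, such that
\[
\phi-p\mathcal G(\Theta^{p-1}\phi)=\sum_iZ_{i,e_i}+o(1).
\]
The vectors $e_i$ are bounded, by almost orthogonality. Fix $i$ and move $P_i$ to $o$. The other bubbles and their derivatives then tend to zero, weakly and almost everywhere. A weak limit $\phi_\infty$ of $\phi$ satisfies
\[
\phi_\infty-p\mathcal G(U^{p-1}\phi_\infty)=Z_{o,e}
\]
for some $e$, and is orthogonal to all $Z_{o,e'}$. Pairing with $Z_{o,e}$ gives $e=0$. Theorem \ref{T1} then gives $\phi_\infty=0$.

By (F1), $\int U_i^{p-1}\phi^2\to0$ for each $i$. Therefore $1=\|\phi\|^2=p\int\Theta^{p-1}\phi^2+o(1)\to0$, which is absurd.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{T3}}
Write $u=\Theta+\phi$ with $\phi\in\mathcal T^\perp$ and $\|\phi\|\le1$. Put $\mathcal E=-\Delta_\alpha u-|u|^{p-1}u$, so that $\|\mathcal E\|_*=\Gamma(u)$. Then
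\begin{equation}\label{phi}
-\Delta_\alpha\phi-p\Theta^{p-1}\phi=\mathcal E+f+\mathcal N(\phi),\qquad
\mathcal N(\phi)=|u|^{p-1}u-\Theta^p-p\Theta^{p-1}\phi .
\end{equation}
We have $|\mathcal N(\phi)|\le C\Theta^{p-2}\phi^2$ if $p\le2$. If $p>2$, the same holds with the additional term $C|\phi|^p$. Thus
\[
\|\mathcal N(\phi)\|_*\le C\|\phi\|^{\min\{p,2\}},\qquad \int|\mathcal N(\phi)|\,\Theta\le C\|\phi\|^2,
\]
where for $p\le2$ the first bound uses $|\mathcal N(\phi)|\le C|\phi|^p$.

Test \eqref{phi} with $Z_{i,e}$, where $|e|\le1$. We have $p\int U_i^{p-1}\phi Z_{i,e}=\langle\phi,Z_{i,e}\rangle=0$ and $(\Theta^{p-1}-U_i^{p-1})U_i\le f$. It follows that
\begin{equation}\label{test}
\Big|\mathcal E(Z_{i,e})+\int fZ_{i,e}\Big|\le C\big(\|\phi\|^2+\zeta(q)\|\phi\|\big).
\end{equation}

\begin{Prop}\label{local}
There is $\delta>0$ with the following property. Suppose that $u\in\D$ lies within $\delta$ of a sum of $\nu$ bubbles whose interaction $q$ is at most $\delta$. Then there are $P_1,\dots,P_\nu$ with
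\[
q\le C\Gamma(u),\qquad \|u-\Theta\|\le C\big(\Gamma(u)+\zeta(q)\big).
\]
\end{Prop}
\begin{proof}
Minimize $\|u-\Theta\|$ over centres within distance $1$ of the given ones. By \eqref{bilip} the minimum is interior. So $\phi=u-\Theta\in\mathcal T^\perp$, with $\|\phi\|\le\delta$ and $q\le C\delta$. Lemmas \ref{inv} and \ref{inter}$(b)$, applied to \eqref{phi}, give
\[
\|\phi\|\le C\big(\Gamma(u)+\zeta(q)\big).
\]
This finishes the proof if $\nu=1$.

Let $\nu\ge2$. Since $\zeta(q)^2=o(q)$, estimate \eqref{test} yields
\begin{equation}\label{force}
\Big|\int fZ_{i,e}\Big|\le C\Gamma(u)+o(q).
\end{equation}
Relabel so that $q=q_{12}$. Let $e_1=0$, and for $i\ne1$ let $e_i$ be the gradient of $\dist(P_1,\cdot)$ at $P_i$. Put
\[
\dot d_{ij}=\partial_{P_i}d_{ij}[e_i]+\partial_{P_j}d_{ij}[e_j].
\]
Then $\dot d_{1j}=1$. For $i,j\ne1$, the function $\dist(P_1,\cdot)$ is convex along the geodesic from $P_i$ to $P_j$, so $\dot d_{ij}\ge0$. By Lemma \ref{inter}$(a)$ and $(c)$,
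\[
\sum_i\int fZ_{i,e_i}=\sum_{i<j}I'(d_{ij})\,\dot d_{ij}+O(q^b)\le-cq .
\]
Comparing this with \eqref{force} gives $q\le C\Gamma(u)$.
\end{proof}

The qualitative decomposition below follows the argument of Struwe \cite{St}.

\begin{Lem}\label{struwe}
Let $u_k\ge0$ be bounded in $\D$, with $\Gamma(u_k)\to0$. Along a subsequence, $u_k=\sum_{i=1}^lU_{P_{i,k}}+o(1)$ in $\D$ for some $l\ge0$, with $q\to0$.
\end{Lem}
\begin{proof}
By the weak limit in the frame $P_k$ we mean the weak limit after applying the inverse of \eqref{group} with $P=P_k$. Suppose that we have found $l\ge0$ frames $P_{i,k}$, with mutual distances tending to infinity, in each of which $u_k$ has weak limit $U$. Put $r_k=u_k-\Theta$. Then $r_k\rightharpoonup0$ in each of these frames, and
\[
\|u_k\|^2=lS^{Q/2}+\|r_k\|^2+o(1).
\]

If $\|r_k\|_{2^*}\to0$, then $-\Delta_\alpha r_k=\mathcal E+(u_k^p-\Theta^p)+f\to0$ in the dual of $\D$, and we are done. Otherwise Lemma \ref{cc}$(a)$ provides a frame in which $r_k$ has a nonzero weak limit. Its distance to each of the previous frames must tend to infinity. This limit is therefore also the weak limit of $u_k$, so it is a non-negative solution of \eqref{crit}. By (F2) and Proposition \ref{class} it is a bubble, and we recentre the frame so that it equals $U$. The energy identity shows that the process stops.
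\end{proof}

Now let $u$ satisfy the hypotheses of Theorem \ref{T3}. If $\Gamma(u)$ is small enough, Lemma \ref{struwe} shows that Proposition \ref{local} applies; the energy condition forces $l=\nu$. The function $\zeta$ is increasing and doubling, and $t\le\zeta(t)$ on $(0,1]$. Hence $\dist_\nu(u)\le C\zeta(\Gamma(u))$. If $\nu=1$, then $q=0$ and the bound is linear. If $\Gamma(u)$ is bounded away from zero, the estimates are trivial, because $\dist_\nu(u)$ is bounded.\qed

\subsection{$Q\ge6$: Optimality of the rate}
Let $\nu\ge2$, and take any configurations with $q\to0$. Note that $q=o(\zeta(q))$.

The operator in Lemma \ref{inv} is self-adjoint on $\mathcal T^\perp$, so it is invertible with a uniform bound. The contraction principle gives $\phi\in\mathcal T^\perp$ with $\|\phi\|\le C\zeta(q)$ and
\begin{equation}\label{LS}
\mathsf P\big(\phi-p\mathcal G(\Theta^{p-1}\phi)\big)=\mathsf P\mathcal G\big(f+\mathcal N(\phi)\big).
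\end{equation}
For $u=\Theta+\phi$, this says that $\mathcal G\mathcal E\in\mathcal T$. By Lemma \ref{inter}, $|\int fZ_{i,e}|\le Cq$ for $|e|\le1$. Together with \eqref{test} and the almost orthogonality of the $Z_{i,e}$, this gives
\[
\Gamma(u)\le Cq .
\]
On the other hand, \eqref{LS} and Lemma \ref{inter}$(b)$ give
\[
C\|\phi\|\ge\|\mathsf P\mathcal Gf\|\ge\|f\|_*-Cq\ge c\zeta(q).
\]

We claim that $\dist_\nu(u)\ge\frac12\|\phi\|$. Let $\Theta'=\sum_jU_{P_j'}$ satisfy $\|u-\Theta'\|\le\|\phi\|$. Then $\|\Theta'-\Theta\|\le2\|\phi\|$, so $\langle\Theta',U_i\rangle\to S^{Q/2}$ for every $i$. Each $P_i$ therefore lies within a bounded distance of some $P_j'$. The $P_i$ are far apart, so this correspondence is a bijection, and we relabel accordingly. By \eqref{bilip}, $\dist(P_i,P_i')\le C\|\phi\|$. Hence $\Theta'-\Theta$ lies within $C\|\phi\|^2$ of $\mathcal T$. Since $\phi\perp\mathcal T$, we get $\|u-\Theta'\|\ge\|\phi\|-C\|\phi\|^2$. This proves the claim.

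It remains to make $u$ non-negative. Let $u_-=\min\{u,0\}$. Then $|u_-|\le|\phi|$, and testing $\mathcal E$ with $u_-$ gives
\[
\|u_-\|^2\le\Gamma(u)\|u_-\|+C\|\phi\|^{p-1}\|u_-\|^2 .
\]
So $\|u_-\|\le Cq$. The function $u_+=u-u_-$ therefore satisfies
\[
\Gamma(u_+)\le Cq,\qquad \|u_+\|^2\to\nu S^{Q/2},\qquad \dist_\nu(u_+)\ge c\zeta(q)\ge c'\zeta(\Gamma(u_+)).
\]
Since $\dist_\nu(u_+)>0$, the upper bound shows that $\Gamma(u_+)>0$. The proof of Theorem \ref{T3} is complete.\qed

\end{document}
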